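# Moore's ergodicity theorem for cocycles and superrigidity of lattice actions on homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that measurable cocycles with values in a Polish group of finite type extend from a sufficiently large subgroup of a Lie group to the whole group, over any probability measure preserving action. We deduce that a lattice in a simple Lie group of higher rank acts in an orbit equivalence superrigid way on $G/Q$ for every proper non-minimal parabolic subgroup $Q$. Popa and Vaes left open the cocycle superrigidity of $\mathrm{SL}_n(\mathbb Z)\curvearrowright\mathbb R^n$ for $n=3,4$. We prove it for $n=4$ and all targets of finite type, and for $n=3$ and all countable or compact targets.

## 1. Introduction

A Polish group is of *finite type* if it is a closed subgroup of the unitary group of a finite von Neumann algebra with separable predual. Countable groups and compact metrizable groups are examples. A nonsingular action is *$\mathcal U_{\rm fin}$-cocycle superrigid* if every measurable cocycle into a group of finite type is cohomologous to a continuous homomorphism. The problem we address is to establish this property, and the resulting orbit equivalence (OE) superrigidity, for the natural actions of higher rank lattices on homogeneous spaces.

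### Previous results

Zimmer's cocycle superrigidity theorem [Zi] concerns algebraic target groups. Furman [Fu1] used it to prove OE superrigidity for many probability measure preserving (p.m.p.) actions of higher rank lattices. Popa [Po] obtained arbitrary targets of finite type for Bernoulli actions of Kazhdan groups.

For lattices acting on homogeneous spaces, the best results we know are those of Popa and Vaes [PV, Theorems 1.3 and 1.6]. They prove:

- $\mathcal U_{\rm fin}$-cocycle superrigidity for lattices of $\mathrm{SL}_n(\mathbb R)$ acting on $n\times k$ matrices when $n\ge 4k+1$, hence on $\mathbb R^n$ when $n\ge5$;
- the same for $\mathrm{SL}_n(\mathbb Z)\ltimes\mathbb Z^n\curvearrowright\mathbb R^n$ when $n\ge5$;
- OE superrigidity on manifolds of flags $V_1\subset\dots\subset V_l\subset\mathbb R^n$ when $n\ge4\dim V_l+1$.

They explicitly leave open the linear action for $n=3,4$ [PV, §5.1]. Their method needs property (T) of the diagonal action on pairs and ergodicity on quadruples, which forces these restrictions. Later work [Io, GIT, DV, VV] treats dense subgroups rather than lattices.

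### New results

Let $L$ be a connected, simply connected Lie group with $H^2(\mathfrak l,\mathbb R)=0$, and let $H<L$ be a closed subgroup. Call $Y\in\mathfrak l$ *split* if $\operatorname{ad}Y$ is diagonalizable over $\mathbb R$. Call $(L,H)$ *admissible* if one of the following holds.

**(a)** $\mathfrak h$ contains a simple subalgebra $\mathfrak g$ of real rank at least $2$ that lies in no proper ideal of $\mathfrak l$.

**(b)** $\mathfrak l$ is simple, and there is a split $Y_0\ne0$ whose centralizer in $\mathfrak l$ lies in $\mathfrak h$ and contains a copy of $\mathfrak{sl}_2(\mathbb R)$.

The condition on $H^2$ is automatic for semisimple $L$. Moore's ergodicity theorem says that $H$-invariant functions on a p.m.p. $L$-space are $L$-invariant. Our main theorem is a nonabelian analogue in degree one.

**Theorem A.** *Let $(L,H)$ be admissible, let $L\curvearrowright X$ be any p.m.p. action on a standard probability space, and let $c:H\times X\to\mathcal G$ be a cocycle into a group of finite type. Let $L\times H$ act on $X$ through its first factor. Then there is a cocycle $\tilde c:(L\times H)\times X\to\mathcal G$ such that*
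$$c(h,x)=\tilde c((h,h),x).$$
*In particular, if $H$ has no nontrivial continuous homomorphism to a group of finite type, then $c$ extends to a cocycle of $L$.*

**Theorem B.** *Let $(L,H)$ be admissible and let $\Lambda<L$ be a closed subgroup such that $L/\Lambda$ has a finite invariant measure. Then the left-right action of $H\times\Lambda$ on $L$ is $\mathcal U_{\rm fin}$-cocycle superrigid.*

Theorem B describes all cocycles of finite type over both $H\curvearrowright L/\Lambda$ and $\Lambda\curvearrowright L/H$.

**Corollary C (flag varieties).** *Let $G$ be a connected simple real Lie group with trivial center and real rank at least $2$. Let $\Gamma<G$ be a lattice and $Q<G$ a proper, non-minimal parabolic subgroup. Let $\widetilde Z$ be the universal cover of $Z=G/Q$, and let $\Gamma^\sharp$ be the group of all lifts of elements of $\Gamma$ to $\widetilde Z$.*

1. *Every cocycle of $\Gamma^\sharp\curvearrowright\widetilde Z$ into a countable group is cohomologous to a homomorphism.*
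2. *Every essentially free ergodic nonsingular action of a countable group that is stably orbit equivalent to $\Gamma\curvearrowright Z$ is conjugate to an action induced from $\Gamma^\sharp/\Sigma\curvearrowright\widetilde Z/\Sigma$, where $\Sigma<\pi_1(Z)$ is normal in $\Gamma^\sharp$.*

This is sharp. For minimal $Q$ the action is amenable [Zi, §4.3], hence orbit equivalent to an action of $\mathbb Z$ [CFW].

**Corollary D.** *The following actions are $\mathcal U_{\rm fin}$-cocycle superrigid.*

1. *Any lattice of $\mathrm{SL}_n(\mathbb R)$ acting on $n\times k$ matrices, for $n\ge k+3$. This includes $\mathrm{SL}_4(\mathbb Z)\curvearrowright\mathbb R^4$.*
2. *$\Gamma\ltimes\mathbb Z^n\curvearrowright\mathbb R^n$, for $n\ge3$ and $\Gamma<\mathrm{SL}_n(\mathbb Z)$ of finite index.*
3. *$\Gamma\times\Gamma'\curvearrowright G'$ by $(\gamma,\gamma')x=\iota(\gamma)x\gamma'^{-1}$. Here $\Gamma<G$ and $\Gamma'<G'$ are lattices in simply connected simple Lie groups, $G$ has real rank at least $2$, and $\iota:G\to G'$ is a nontrivial continuous homomorphism.*

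**Theorem E.** *Let $\Gamma<\mathrm{SL}_3(\mathbb R)$ be a lattice. Every cocycle of $\Gamma\curvearrowright\mathbb R^3$ into a countable or compact metrizable group is cohomologous to a homomorphism.*

Countable targets suffice for OE superrigidity. We do not decide whether Theorem E holds for all targets of finite type. This is the only part of the Popa–Vaes question that we leave open.

### Method

Bader, Furman, Gorodnik and Weiss [BFGW] classify equivariant maps by exchanging $\Lambda\curvearrowright L/H$ for the p.m.p. action $H\curvearrowright L/\Lambda$, where Borel density and the Mautner phenomenon apply. We make the same exchange for cocycles.

The target now has no algebraic structure, so we apply the Borel density principle to *frequencies*. Suppose $a$ contracts a subgroup $U$ and commutes with a copy $S$ of $\mathrm{SL}_2(\mathbb R)$ that normalizes $U$. For abelian $U$, oscillation of the functions $c(a^n,\cdot)$ along $U$ would produce an $S$-invariant measure on a projective space of frequency directions. Borel density excludes this when $S$ has no fixed vectors. Section 3 gives a rigorous version for nilpotent $U$. It is inspired by Burger's proof of relative property (T) [Bu] and by microlocal defect measures [Ge].

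The outcome is that merely measurable cocycles have stable holonomies. We assemble these into a central extension of $L$, as in the geometric method for Hölder cocycles of Damjanović–Katok and Vinhage–Wang [DK, VW].

## 2. Lifts and holonomies

Write $\mathcal G\subset\mathcal U(N)$, where $N$ has a faithful normal tracial state. Put $M=L^\infty(X,N)$, with its trace norm $\|\cdot\|_2$ and the action $(\sigma_gf)(x)=f(g^{-1}x)$. The group $\mathcal F=L^0(X,\mathcal G)$ of measurable maps is closed in $\mathcal U(M)$. Form the Polish group
$$E=\mathcal F\rtimes L,\qquad p:E\to L.$$
We write its elements as $fg$, so that $gfg^{-1}=\sigma_g(f)$.

A cocycle $c$ of $H$ is the same thing as a homomorphic lift
$$h\mapsto\hat h=w_hh\in E,\qquad w_h(x)=c(h,h^{-1}x).$$
This lift is continuous. Indeed, a measurable map from a Lie group to a Polish group that is almost everywhere multiplicative agrees almost everywhere with a continuous homomorphism [Mo, Theorem 3]. In particular, measurable homomorphisms are continuous.

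On each fibre of $p$ put $d(fg,f'g)=\|f-f'\|_2$. This distance is invariant under left and right multiplication by $E$.

Let $Y\in\mathfrak h$ be split and let $a=\exp Y$. Let $\mathfrak u_Y$ be the sum of the eigenspaces of $\operatorname{ad}Y$ with negative eigenvalues. Then $U_Y=\exp\mathfrak u_Y$ is a simply connected nilpotent Lie subgroup, contracted by $\theta(u)=aua^{-1}$.

A *$Y$-holonomy* of $u\in U_Y$ is an element $\kappa\in p^{-1}(u)$ such that $\hat a^n\kappa\hat a^{-n}\to1$ as $n\to+\infty$. Put
$$\kappa_n(u)=\hat a^{-n}\,\theta^n(u)\,\hat a^n\in p^{-1}(u).$$
Since $d(\kappa,\kappa_n(u))=d(\hat a^n\kappa\hat a^{-n},\theta^nu)$, we have the following facts.

- **(H1)** $\kappa$ is a $Y$-holonomy of $u$ if and only if $\kappa_n(u)\to\kappa$. In particular, it is unique.
- **(H2)** The elements that have a $Y$-holonomy form a subgroup, on which holonomy is a homomorphism. On any Lie subgroup where it is defined, this homomorphism is Borel by (H1), hence continuous.
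- **(H3)** If $z\in E$ commutes with $\hat a$ and $p(z)$ normalizes $U_Y$, then conjugation by $z$ takes $Y$-holonomies to $Y$-holonomies.

## 3. Existence of holonomies

**Proposition 1.** *Let $\mathfrak s\subset\mathfrak h$ be a copy of $\mathfrak{sl}_2(\mathbb R)$ commuting with a split $Y\in\mathfrak h$. Let $V\subset\mathfrak u_Y$ be an $\mathfrak s$-submodule of one eigenspace of $\operatorname{ad}Y$, with no nonzero $\mathfrak s$-invariant vectors. Then every element of $\exp V$ has a $Y$-holonomy.*

Let $S<H$ be the connected Lie subgroup with Lie algebra $\mathfrak s$, and let $U$ be the group generated by $\exp V$. Multiplying $Y$ by a positive number does not change the notion of holonomy, so we may assume that $\operatorname{Ad}a$ acts on $V$ by $1/2$. Then $U$ is a stratified nilpotent group with first layer $V$, and $\theta$ is the dilation by $1/2$. The group $S$ acts on $U$ by conjugation, commuting with $\theta$.

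We use two published results.

**Relative property (T).** By [CMS, Corollary 1.4], the pair $(S\ltimes U,U)$ has relative property (T) if the closure of the image of $S$ in $\mathrm{GL}(W)$ is nonamenable for every nonzero quotient module $W$ of $U/[U,U]\cong V$. This holds here. So there are compact sets $K_S\subset S$, $K_U\subset U$ and $\varepsilon>0$ such that
$$\varepsilon\|\xi\|\le\max_{g\in K_S\cup K_U}\|\pi(g)\xi-\xi\|\tag{1}$$
for every vector $\xi$ of every unitary representation $\pi$ of $S\ltimes U$ without nonzero $U$-invariant vectors.

**The heat kernel.** The sub-Laplacian of $U$ has a heat semigroup $(\eta_t)_{t>0}$ of symmetric probability densities in the Schwartz space $\mathcal S(U)$, and $\theta_*\eta_t=\eta_{t/4}$ [FS, Chapter 1].

Call a sequence $(b_n)$ in $M$ *equicontinuous* if $\sup_n\|\sigma_u(b_n)-b_n\|_2\to0$ as $u\to e$ in $U$.

**Lemma 2.** *Let $F_n\in M$ be unitaries. Suppose that for every $s\in S$ there are equicontinuous sequences of unitaries $(b_n)$, $(b'_n)$ with $\sigma_s(F_n)=b_nF_nb_n'$. Then $(F_n)$ is equicontinuous.*

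*Proof.* Suppose not. After passing to a subsequence, there are $u_n\to e$ with
$$\inf_n\|\sigma_{u_n}(F_n)-F_n\|_2>0.\tag{2}$$

We regard $f\in\mathcal S(U)$ as the measure $f(u)\,du$, and write
$$f_j=\theta^j_*f,\qquad f^*(u)=\overline{f(u^{-1})},\qquad \sigma(f)=\int f(u)\sigma_u\,du.$$
Let $\mathcal S_0$ be the space of Schwartz functions of integral zero. Let $|u|$ be the Carnot–Carathéodory distance from $e$ to $u$, and $\nabla$ the left-invariant horizontal gradient. Then $|\theta u|=|u|/2$, and integration along horizontal paths gives
$$\|f*\delta_u-f\|_1\le|u|\,\|\nabla f\|_1.\tag{3}$$
Put $\nu(f)=\|\nabla f\|_1+\int|u||f(u)|\,du$. This is a continuous seminorm on $\mathcal S(U)$.

*Step 1: a square function bound.* For $f\in\mathcal S_0$ and $k\ge j$, (3) gives
$$\|f_j*f_k^*\|_1=\|f*f^*_{k-j}\|_1\le2^{j-k}\|\nabla f\|_1\int|u||f(u)|\,du.$$
Taking adjoints handles $k<j$. The Schur test applied to the operator matrix $(\sigma(f_j)\sigma(f_k)^*)_{j,k}$ now yields
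$$\sum_{j\in\mathbb Z}\|\sigma(f_j)\xi\|_2^2\le\nu(f)^2\|\xi\|_2^2\qquad(\xi\in L^2(M)).\tag{4}$$

*Step 2: a seminorm that sees only high frequencies.* Fix a free ultrafilter $\omega$. For a bounded sequence $B=(B_n)$ in $M$ and $f\in\mathcal S_0$, define
$$\|f\|_B^2=\lim_{r\to\infty}\ \lim_{n\to\omega}\ \sum_{j\ge r}\|\sigma(f_j)B_n\|_2^2 .$$
The outer limit is monotone. The seminorm $\|\cdot\|_B$ satisfies the parallelogram law. It is invariant under $\theta_*$, which only shifts $r$. It is invariant under $f\mapsto\delta_u*f$, because $\sigma((\delta_u*f)_j)=\sigma_{\theta^ju}\sigma(f_j)$. By (4),
$$\big|\|f\|_B-\|f\|_{B'}\big|\le\nu(f)\sup_n\|B_n-B_n'\|_2.\tag{5}$$
In particular $\|f\|_F\le\nu(f)$.

*Step 3: equicontinuous multipliers do not change the seminorm.* Let $b,b'$ be equicontinuous sequences of unitaries, and let $\epsilon_1>0$. Choose a smooth probability density $\psi$ with small compact support, so that the contractions $\tilde b_n=\sigma(\psi)b_n$ and $\tilde b_n'=\sigma(\psi)b_n'$ are within $\epsilon_1$ of $b_n$ and $b_n'$ in $\|\cdot\|_2$ for all $n$.

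By (3) applied to $\psi^*$, we have the operator norm bound
$$\|\sigma_u(\tilde b_n)-\tilde b_n\|\le\|\delta_u*\psi-\psi\|_1\le c_\psi|u|,$$
and likewise for $\tilde b'_n$. Hence
$$\big\|\sigma(f_j)(\tilde b_nF_n\tilde b_n')-\tilde b_n\,(\sigma(f_j)F_n)\,\tilde b_n'\big\|_2\le2c_\psi\,2^{-j}\int|u||f(u)|\,du.$$
Thus $\|f\|_{\tilde bF\tilde b'}\le\|f\|_F$. By (5), $\|f\|_{bFb'}\le\|f\|_F+2\epsilon_1\nu(f)$. Let $\epsilon_1\to0$, and then apply the same argument to the adjoint multipliers. This gives $\|f\|_{bFb'}=\|f\|_F$.

Since $S$ commutes with $\theta$, we have $\|s_*f\|_{\sigma_s(F)}=\|f\|_F$. The hypothesis of the lemma therefore implies $\|s_*f\|_F=\|f\|_F$ for all $s\in S$.

*Step 4: a spectral gap.* Let $\mathcal H$ be the Hausdorff completion of $(\mathcal S_0,\|\cdot\|_F)$. By Steps 2 and 3 it carries a unitary representation $\pi$ of $(S\times\langle\theta\rangle)\ltimes U$. This representation is continuous because $\|\cdot\|_F\le\nu$.

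Put $\varphi=\eta_1$. For $f\in\mathcal S_0$ we have $\varphi*f_k\to(\int f)\varphi=0$ in $\mathcal S(U)$ as $k\to+\infty$. So
$$\|\pi(\varphi_{-k})f\|_F=\|\varphi_{-k}*f\|_F=\|\varphi*f_k\|_F\to0 .$$
Each $\varphi_{-k}$ is a probability measure, so $f$ is orthogonal to all $U$-invariant vectors. Thus $\mathcal H$ has no nonzero $U$-invariant vectors.

Apply (1) to $\pi(\theta)^{-k}\xi$ and let $k\to+\infty$. The displacement by $K_S$ does not depend on $k$, and the displacement by $K_U$ tends to zero. Hence
$$\varepsilon\|\xi\|_F\le\max_{s\in K_S}\|\pi(s)\xi-\xi\|_F\qquad(\xi\in\mathcal H).$$
Take $\xi=\varphi_k-\varphi$. Since $s_*\xi-\xi=(s_*\varphi-\varphi)_k-(s_*\varphi-\varphi)$, we obtain
$$\sup_{k\ge1}\|\varphi_k-\varphi\|_F\le\frac2\varepsilon\max_{s\in K_S}\nu(s_*\varphi-\varphi)<\infty.\tag{6}$$

*Step 5: no mass escapes to high frequencies.* Write $\sigma(\eta_t)=e^{-t\Delta}$ with $\Delta\ge0$ self-adjoint on $L^2(M)$, and put
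$$m=\lim_{R\to\infty}\lim_{n\to\omega}\|1_{[R,\infty)}(\Delta)F_n\|_2^2 .$$
If $\lambda\ge4^{r+k}$, at least $k-1$ integers $j\ge r$ satisfy both $4^{-j}\lambda\ge1$ and $4^{-j-k}\lambda\le1/4$. For each of them,
$$\big(e^{-4^{-j-k}\lambda}-e^{-4^{-j}\lambda}\big)^2\ge(e^{-1/4}-e^{-1})^2>\tfrac16 .$$
The spectral theorem gives $\|\varphi_k-\varphi\|_F^2\ge(k-1)m/6$. By (6), $m=0$. Consequently
$$\lim_{t\to0}\lim_{n\to\omega}\|F_n-\sigma(\eta_t)F_n\|_2=0.$$
This contradicts (2), because
$$\|\sigma_{u_n}(F_n)-F_n\|_2\le2\|F_n-\sigma(\eta_t)F_n\|_2+\|\delta_{u_n}*\eta_t-\eta_t\|_1.\qquad\blacksquare$$

*Proof of Proposition 1.* Put $F_n=w_{a^{-n}}$ for $n\ge0$. Since $\hat s$ commutes with $\hat a^{-n}$,
$$\sigma_s(F_n)=w_s^*\,F_n\,\sigma_{a^{-n}}(w_s).$$
The constant sequence $(w_s^*)$ is equicontinuous. So is $(\sigma_{a^{-n}}(w_s))$, because
$$\|\sigma_u\sigma_{a^{-n}}(w_s)-\sigma_{a^{-n}}(w_s)\|_2=\|\sigma_{\theta^nu}(w_s)-w_s\|_2 .$$
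By Lemma 2, $(F_n)$ is equicontinuous. Now $\kappa_n(u)=F_nuF_n^{-1}$ and $\kappa_{k+n}(u)=\hat a^{-k}\kappa_n(\theta^ku)\hat a^k$. Therefore, for $u\in U$,
$$d(\kappa_{k+n}(u),\kappa_k(u))=d(\kappa_n(\theta^ku),\theta^ku)=\|\sigma_{\theta^ku}(F_n)-F_n\|_2 .$$
This tends to $0$ as $k\to\infty$, uniformly in $n$. So $\kappa_n(u)$ converges, and (H1) applies. $\blacksquare$

## 4. Holonomies in all directions

Let $(L,H)$ be admissible. We choose a two-dimensional abelian subalgebra $\mathfrak a\subset\mathfrak h$ of split elements.

In case (a), $\mathfrak g$ contains a subalgebra isomorphic to $\mathfrak{sl}_3(\mathbb R)$ or $\mathfrak{sp}_4(\mathbb R)$ [Ma, I.1.6.2]. Let $\mathfrak a$ be a split Cartan subalgebra of it.

In case (b), let $\mathfrak s\cong\mathfrak{sl}_2(\mathbb R)$ centralize $Y_0$, let $T\in\mathfrak s$ be the standard diagonal element, and put $\mathfrak a=\mathbb RY_0+\mathbb RT$.

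Write $\mathfrak l=\bigoplus_{\alpha\in\mathfrak a^*}\mathfrak l_\alpha$ for the weight decomposition, and $\mathfrak z_Y$ for the centralizer of $Y$.

**Lemma 3.** *Let $0\ne Y\in\mathfrak a$. Then $U_Y$ and $U_{-Y}$ generate $L$. If $\alpha\ne0$ and $\alpha(Y)=0$, then $\mathfrak l_\alpha$ is spanned by brackets $[\mathfrak l_\beta,\mathfrak l_\gamma]$ with $\beta+\gamma=\alpha$ and $\beta(Y)=-\gamma(Y)\ne0$. Such $\beta,\gamma$ are linearly independent, so $\mathfrak l_\beta$ and $\mathfrak l_\gamma$ lie in a common $\mathfrak u_{Y'}$ with $Y'\in\mathfrak a$.*

*Proof.* The subspace
$$\mathfrak u_Y+\mathfrak u_{-Y}+\sum_{\beta(Y)=-\gamma(Y)\ne0}[\mathfrak l_\beta,\mathfrak l_\gamma]$$
is normalized by $\mathfrak z_Y$ and by $\mathfrak u_{\pm Y}$, so it is an ideal. In case (a) it meets $\mathfrak g$ nontrivially, and in case (b) it is nonzero. In both cases it equals $\mathfrak l$. The first two assertions follow. If $\beta,\gamma$ were dependent, they would be multiples of $\alpha$ and would vanish on $Y$. $\blacksquare$

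The exponential map is injective on $\bigcup_{Y\in\mathfrak a}\mathfrak u_Y$. Indeed, these vectors are ad-nilpotent, so two of them with the same exponential differ by a central vector. Central vectors have weight zero, so this difference vanishes.

**Proposition 4.** *There is a map $\kappa:\bigcup_{Y\in\mathfrak a}U_Y\to E$ whose restriction to each $U_Y$ is the $Y$-holonomy. In particular, each restriction is a continuous homomorphism.*

*Proof.* For $\alpha\ne0$, call $v\in\mathfrak l_\alpha$ *good* if, for some $Y\in\mathfrak a$ with $\alpha(Y)<0$, every $\exp(tv)$ has a $Y$-holonomy $\kappa_v(t)$.

By (H2), $\kappa_v$ is continuous. By (H3), conjugation by the lift of $\exp Y'$, for $Y'\in\mathfrak a$, takes $\kappa_v(t)$ to $\kappa_v(e^{\alpha(Y')}t)$. Thus $\kappa_v(t)$ is also the $Y'$-holonomy whenever $\alpha(Y')<0$.

By (H2), the good vectors in $\mathfrak l_\alpha$ therefore form a subspace, and the bracket of good vectors with linearly independent weights is good. Vectors in $\mathfrak h\cap\mathfrak l_\alpha$ are good, since the given lift of $H$ supplies their holonomies.

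Suppose $\mathfrak s\subset\mathfrak h$ is a copy of $\mathfrak{sl}_2(\mathbb R)$ with diagonal element $T\in\mathfrak a$, and $Y\in\mathfrak a$ centralizes $\mathfrak s$. Then
$$\alpha(T)\ne0\ \text{ and }\ \alpha(Y)\ne0\quad\Longrightarrow\quad\text{all of }\mathfrak l_\alpha\text{ is good.}\tag{7}$$
To see this, change the sign of $Y$ so that $\alpha(Y)<0$, and apply Proposition 1 to $V=[\mathfrak s,\ker(\operatorname{ad}Y-\alpha(Y))]$. This module contains $\mathfrak l_\alpha$ because $\alpha(T)\ne0$. It has no invariant vectors by complete reducibility.

In case (a), the two simple roots give triples $(\mathfrak s_i,T_i,Y_i)$, $i=1,2$, where $Y_i$ spans the kernel of the $i$-th root. The simple roots are neither proportional nor orthogonal, so $T_1,Y_1,T_2,Y_2$ span four distinct lines. A nonzero weight vanishes on at most one of these lines. So (7) applies for some $i$.

In case (b), let $\alpha(T)\ne0$. Then $\mathfrak l_\alpha$ is good, by (7) if $\alpha(Y_0)\ne0$, and because it lies in $\mathfrak h$ otherwise. The nonzero weights with $\alpha(T)=0$ are then handled by Lemma 3 with $Y=T$.

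So all vectors of nonzero weight are good, and $Y$-holonomy is defined on all of $U_Y$. The $Y$- and $Y'$-holonomies agree on $U_Y\cap U_{Y'}=\exp(\mathfrak u_Y\cap\mathfrak u_{Y'})$, since this group is generated by exponentials of weight vectors. $\blacksquare$

## 5. Proof of Theorem A

Let $\widehat L<E$ be the group generated by all $\kappa(U_Y)$, $Y\in\mathfrak a$. By Lemma 3 it projects onto $L$.

**Proposition 5.** *The kernel $\widehat L\cap\mathcal F$ is central in $\widehat L$.*

*Proof.* For $0\ne Y\in\mathfrak a$, let $Z_Y$ be the connected subgroup with Lie algebra $\mathfrak z_Y$.

Multiplication $U_Y\times Z_Y\times U_{-Y}\to L$ is injective. Indeed, if $u\in U_Y\cap Z_YU_{-Y}$, then $\operatorname{Ad}(u)Y-Y\in\mathfrak u_Y\cap\mathfrak u_{-Y}=0$. So $u$ is both centralized and contracted by $\exp Y$, and $u=e$. Likewise $Z_Y\cap U_{-Y}=\{e\}$.

Let $\widehat Z_Y$ be the group of $z\in p^{-1}(Z_Y)$ such that
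$$z\kappa(u)z^{-1}=\kappa\big(p(z)\,u\,p(z)^{-1}\big)\tag{8}$$
for all $u\in U_Y\cup U_{-Y}$. Put
$$\Omega_Y=\kappa(U_Y)\,\widehat Z_Y\,\kappa(U_{-Y}).$$
The kernels of the nonzero weights cut $\mathfrak a\setminus\{0\}$ into finitely many rays and open sectors. The set $\Omega_Y$ depends only on the ray or sector containing $Y$.

*Claim.* There is a neighbourhood $O$ of $e$ in $L$ such that $\Omega=\Omega_Y\cap p^{-1}(O)$ does not depend on $Y$.

It suffices to compare $Y$ in a sector with $Y'$ on one of its boundary rays. Put $\mathfrak w_\pm=\mathfrak u_{\pm Y}\cap\mathfrak z_{Y'}$, so that
$$\mathfrak u_{\pm Y}=\mathfrak u_{\pm Y'}\oplus\mathfrak w_\pm,\qquad\mathfrak z_{Y'}=\mathfrak w_+\oplus\mathfrak l_0\oplus\mathfrak w_-.$$
By the inverse function theorem, every $x\in E$ with $p(x)$ near $e$ has the form
$$x=\kappa(u_+)\,\kappa(w_+)\,z\,\kappa(w_-)\,\kappa(u_-),$$
with $u_\pm\in U_{\pm Y'}$, $w_\pm\in\exp\mathfrak w_\pm$ and $p(z)\in\exp\mathfrak l_0$.

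By (H3), $\kappa(w_\pm)$ commutes with the lift of $\exp Y'$. By (H3) again, $\kappa(w_\pm)\in\widehat Z_{Y'}$. The injectivity above now shows that $x\in\Omega_Y$ if and only if $z\in\widehat Z_Y$, and that $x\in\Omega_{Y'}$ if and only if $z\in\widehat Z_{Y'}$.

Clearly $z\in\widehat Z_Y$ implies $z\in\widehat Z_{Y'}$. Conversely, let $z\in\widehat Z_{Y'}$. The element $p(z)$ normalizes every $U_{Y''}$, and in each $U_{Y''}$ the solutions $u$ of (8) form a subgroup. Equation (8) holds on $\exp\mathfrak l_\beta$ whenever $\beta(Y')\ne0$. It therefore holds on the one-parameter groups generated by the brackets in Lemma 3, applied to $Y'$. These brackets span $\mathfrak w_\pm$, so (8) holds on $U_{\pm Y}$. This proves the claim.

The claim has two consequences. First, if $x\in\Omega$, $u\in U_Y$ and $u\,p(x)\in O$, then $\kappa(u)x\in\Omega$. Second, an element of $\Omega\cap\mathcal F$ lies in every $\widehat Z_Y$, so it centralizes $\widehat L$.

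Let $K$ be the intersection of $\mathcal F$ with the center of $\widehat L$. Since $1\in\Omega$, we obtain:

$(*)$ If $u_1,\dots,u_m\in\bigcup U_Y$, all partial products $u_i\cdots u_1$ lie in $O$, and $u_m\cdots u_1=e$, then $\kappa(u_m)\cdots\kappa(u_1)\in K$.

Choose a connected symmetric open neighbourhood $O_1$ of $e$ with $O_1^2\subset O$. The $\mathfrak u_Y$ generate $\mathfrak l$. By Chow's theorem, every $g\in O_1$ is therefore a product $u_m\cdots u_1$ of elements of $\bigcup U_Y$ with all partial products in $O_1$. Set
$$j(g)=\kappa(u_m)\cdots\kappa(u_1)K\in\widehat L/K.$$
By $(*)$, $j$ is well defined, and $j(gg')=j(g)j(g')$ whenever $g,g',gg'\in O_1$.

Since $L$ is simply connected, $j$ extends to a homomorphism of abstract groups $L\to\widehat L/K$, by the monodromy principle [Ch, Chapter II, §VII]. For small $u\in U_Y$, and hence for all $u\in U_Y$, we have $j(u)=\kappa(u)K$. So $j\circ p$ is the quotient map $\widehat L\to\widehat L/K$. Therefore $\widehat L\cap\mathcal F=K$. $\blacksquare$

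**Proposition 6.** *There is a continuous homomorphic lift $C:L\to E$ that extends $\kappa$.*

*Proof.* The group $K$ generates an abelian von Neumann subalgebra $L^\infty(W)\subset M$. Its unitary group $\mathcal T=L^0(W,\mathbb T)$ commutes with $\widehat L$ inside $\mathcal U(M)\rtimes L$. Since $\widehat L$ is $\sigma$-compact, there is a Borel section $r:L\to\widehat L$. Its defect $r(g)r(g')r(gg')^{-1}$ is a Borel $2$-cocycle with values in $\mathcal T$.

Bargmann's theorem [Ba] states that every Borel $2$-cocycle $L\times L\to\mathbb T$ is a coboundary when $L$ is simply connected and $H^2(\mathfrak l,\mathbb R)=0$. The same holds for cochains defined almost everywhere [Mo, Theorem 5]. Admissibility makes $L$ perfect, so the primitive is unique. Thus the coboundary map is a continuous bijection from $L^0(L,\mathbb T)$ onto the Polish group of $2$-cocycles, and its inverse is Borel.

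By Fubini's theorem we may apply this inverse at almost every point of $W$. We obtain a measurable $b:L\to\mathcal T$ such that $g\mapsto b(g)r(g)$ is almost everywhere multiplicative. This map agrees almost everywhere with a continuous homomorphic lift $C:L\to\mathcal U(M)\rtimes L$. Every element of $L$ is a product of two points where they agree, so $C(L)\subset\mathcal T\widehat L$.

On each $U_Y$, the map $u\mapsto\kappa(u)^{-1}C(u)$ is a continuous homomorphism to the abelian group $\mathcal T$. So $C=\kappa$ on each $[U_Y,U_Y]$. By Lemma 3, each nonzero weight space is spanned by vectors that lie in various $[\mathfrak u_{Y'},\mathfrak u_{Y'}]$. Hence $C=\kappa$ on every $U_Y$, and $C(L)=\widehat L\subset E$. $\blacksquare$

*End of the proof of Theorem A.* We show that for every $h\in H$,
$$\hat h\,C(g)\,\hat h^{-1}=C(hgh^{-1})\qquad(g\in L).\tag{9}$$

Since $\mathfrak a\subset\mathfrak h$, the algebra $\mathfrak h$ is the sum of its weight spaces. If $h\in\exp(\mathfrak h\cap\mathfrak l_\alpha)$ with $\alpha\ne0$, then $\hat h=\kappa(h)=C(h)$, so (9) holds. If $h\in\exp(\mathfrak h\cap\mathfrak l_0)$, then (9) follows from (H3). So (9) holds on the identity component $H^\circ$.

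For arbitrary $h\in H$, the continuous lift $C'(g)=\hat hC(h^{-1}gh)\hat h^{-1}$ also satisfies (9) for the elements of $H^\circ$, since $H^\circ$ is normal. Hence $C'(u)$ is a $Y$-holonomy for $u\in U_Y$ and $Y\in\mathfrak a$. By (H1), $C'=C$. This proves (9).

By (9), the element $\delta(h)=C(h)^{-1}\hat h\in\mathcal F$ commutes with $C(L)$. It follows that $\delta:H\to\mathcal F$ is a continuous homomorphism. The homomorphism $(g,h)\mapsto C(g)\delta(h)$ defines the required cocycle $\tilde c$. The last assertion of the theorem holds because $\mathcal F$ is of finite type. $\blacksquare$

## 6. Reciprocity and the applications

We use the following standard form of Frobenius reciprocity; compare the proof of [PV, Lemma 3.2].

**(R)** Let a locally compact second countable group $D$ act nonsingularly on $Z$. Let $R\lhd D$ be closed, and suppose $Z\cong R\times(R\backslash Z)$ as an $R$-space. Then pull-back is a bijection from the cohomology classes of cocycles of $D/R\curvearrowright R\backslash Z$ to those of $D\curvearrowright Z$, for any Polish target.

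Indeed, Fubini's theorem lets one make any cocycle trivial on $R$. Its values are then $R$-invariant functions. So is any transfer function between two cocycles that are trivial on $R$.

*Proof of Theorem B.* The action is $(h,\lambda)y=hy\lambda^{-1}$. By (R) with $R=\Lambda$, a given cocycle is cohomologous to the pull-back of a cocycle $c$ of $H\curvearrowright L/\Lambda$. Take $\tilde c$ from Theorem A, and pull it back to the action
$$L\times H\times\Lambda\curvearrowright L,\qquad(g,h,\lambda)y=gy\lambda^{-1}.$$
By (R) with $R=L$, the result is cohomologous to a continuous homomorphism $\rho(h,\lambda)$ of $H\times\Lambda$. Now restrict to the subgroup $\{(h,h,\lambda)\}$. $\blacksquare$

We record two consequences of the definitions and (R).

- **(D1)** Suppose $H'\lhd H$ is closed and every continuous homomorphism $H'\to\mathcal G$ is trivial. Then $\rho$ is trivial on $H'$, so every $\mathcal G$-valued cocycle of $\Lambda\times(H/H')\curvearrowright L/H'$ is cohomologous to a homomorphism.
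- **(D2)** Cocycle superrigidity passes to the quotient by a normal subgroup that acts trivially. A pulled-back cocycle is trivial on that subgroup, and so is any cocycle cohomologous to it.

*Proof of Corollary C.* Let $L$ be the universal cover of $G$, and let $\Lambda$ and $H$ be the preimages of $\Gamma$ and $Q$. A Levi subalgebra of $\mathfrak h$ is the centralizer of a nonzero split element. It contains $\mathfrak{sl}_2(\mathbb R)$ because $Q$ is not minimal. So (b) holds.

We have $\widetilde Z=L/H^\circ$ and $\pi_1(Z)=H/H^\circ$, and $\Gamma^\sharp$ is the image of $\Lambda\times(H/H^\circ)$. Homomorphisms from $H^\circ$ to a countable discrete group are trivial when continuous. So (D1) and (D2) prove part 1.

The action $\Gamma^\sharp\curvearrowright\widetilde Z$ is essentially free, being a faithful analytic action of a countable group on a connected manifold. It is ergodic, because $H^\circ\curvearrowright L/\Lambda$ is ergodic by the Mautner phenomenon. It is stably orbit equivalent to $\Gamma\curvearrowright Z$.

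By part 1 and [DV, Lemma 2.4], every essentially free ergodic action that is stably orbit equivalent to it is conjugate to an induction of $\Gamma^\sharp/\Sigma\curvearrowright\widetilde Z/\Sigma$, where $\Sigma\lhd\Gamma^\sharp$ has a fundamental domain. By Margulis' normal subgroup theorem [Ma, Chapter IV], the image of $\Sigma$ in $\Gamma$ is trivial or of finite index.

Suppose it has finite index. The group $\pi_1(Z)$ is virtually abelian, because the center of $L$ maps onto a finite index subgroup of it. Hence $\Gamma^\sharp/\Sigma$ is amenable, and so is the action $\Gamma\curvearrowright G/Q$. This forces $Q$ to be amenable [Zi, §4.3], which is false. Hence $\Sigma<\pi_1(Z)$. $\blacksquare$

*Proof of Corollary D.* In each case we choose a pair satisfying (a).

1. Let $L$ be the universal cover of $\mathrm{SL}_n(\mathbb R)$, and $H$ the stabilizer of a matrix of rank $k$. The group $H$ is connected, because the conull orbit $L/H$ is simply connected. It covers $\mathrm{SL}_{n-k}(\mathbb R)\ltimes\mathbb R^{k(n-k)}$, and $n-k\ge3$.
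2. Let $H$ be the universal cover of $\mathrm{SL}_n(\mathbb R)$, and $L=H\ltimes\mathbb R^n$. By Hochschild–Serre, $H^2(\mathfrak l,\mathbb R)$ is the space of invariant alternating $2$-forms on $\mathbb R^n$. This is zero for $n\ge3$.
3. Let $L=G\times G'$, and let $H$ be the graph of $\iota$.

In each case $H$ is generated by elements that have a sequence of conjugates tending to $e$. Groups of finite type have bi-invariant metrics, so continuous homomorphisms from $H$ to them are trivial. Let $\Lambda$ be the preimage in $L$ of the acting lattice, and apply (D1) with $H'=H$, followed by (D2). $\blacksquare$

## 7. Proof of Theorem E

Let $H_0=S\ltimes U$ be the stabilizer of $e_1$ in $\mathrm{SL}_3(\mathbb R)$, where now $S=\mathrm{SL}_2(\mathbb R)$ and $U=\mathbb R^2$. By (R), the given cocycle corresponds to a cocycle $c$ of $H_0$ on $X=\mathrm{SL}_3(\mathbb R)/\Gamma$. The group $U$ is ergodic on $X$ by Moore's theorem.

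Let $A$ consist of the matrices $a_t=\operatorname{diag}(e^{2t},e^{-t},e^{-t})$. We first extend $c$ to $H_0\rtimes A$, by a local rigidity argument of the kind used in [Po, Fu2, Io].

Use the notation of Section 2 for the group $\mathrm{SL}_3(\mathbb R)$. Put $w^t_h=\sigma_{a_t}(w_{a_{-t}ha_t})$, and define unitary representations of $H_0$ on $L^2(M)$ by
$$\pi_t(h)\xi=w_h\,\sigma_h(\xi)\,(w^t_h)^*.$$
An element $f\in\mathcal F$ is $\pi_t$-fixed exactly when conjugation by $fa_t$ takes $\hat h$ to $\widehat{a_tha_{-t}}$ for all $h\in H_0$. So we need a continuous one-parameter group $t\mapsto f_ta_t$ with each $f_t$ fixed by $\pi_t$.

As $t\to0$, $w_h^t\to w_h$ uniformly on compact sets. By relative property (T) of $(H_0,U)$, there are $\pi_t(U)$-fixed vectors $\xi_t$ with $\|\xi_t-1\|_2\to0$.

**Countable $\mathcal G$.** Let $N$ be the group von Neumann algebra, so that $L^2(M)=L^2(X\times\mathcal G)$. The number of $g\in\mathcal G$ with $|\xi_t(x,g)|>1/2$ is a $U$-invariant function of $x$. For small $t$ it equals $1$ on a set of positive measure, hence almost everywhere. This unique $g$ defines a $\pi_t(U)$-fixed element $f_t\in\mathcal F$, and $f_t\to1$.

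By ergodicity, two $\pi_t(U)$-fixed elements of $\mathcal F$ agree almost everywhere or differ almost everywhere. So these elements form a discrete set. The connected group $H_0$ preserves this set, and hence fixes $f_t$. For small $t,t'$, the fixed elements $f_t\sigma_{a_t}(f_{t'})$ and $f_{t+t'}$ are both close to $1$, so they are equal. This local one-parameter group extends to $\mathbb R$.

**$\mathcal G=\mathrm U(m)$.** Let $N=M_m(\mathbb C)$. Pointwise inner products of $\pi_t(U)$-fixed vectors are constant, so these vectors form a finite-dimensional space. The group $S$ acts unitarily on it, hence trivially. So $\xi_t$ is $\pi_t(H_0)$-fixed.

The singular values of $\xi_t(x)$ are constant in $x$, and they are nonzero for small $t$. The polar part of $\xi_t$ is therefore a $\pi_t$-fixed unitary. Consider the closed subgroup
$$\{fa_t:\ t\in\mathbb R,\ f\in\mathcal F\text{ is }\pi_t\text{-fixed}\}\subset E.$$
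It maps onto $\mathbb R$, and the kernel is the unitary group of a finite-dimensional algebra. So it is a Lie group, and it contains the required one-parameter group.

**Compact $\mathcal G$.** Embed $\mathcal G$ in a countable product $\mathcal G'=\prod_i\mathrm U(m_i)$. The previous case extends $c$ to $H_0A$ with values in $\mathcal G'$.

**Conclusion.** Let $L$ be the universal cover of $\mathrm{SL}_3(\mathbb R)$. The preimage of $H_0A$ satisfies (b) with $Y_0=\operatorname{diag}(2,-1,-1)$, so Section 5 provides $C$ and $\delta$. As in Corollary D, the preimage $\widetilde H_0$ of $H_0$ is connected and has no nontrivial continuous homomorphism to a group of finite type. Thus $\delta$ is trivial on $\widetilde H_0$, and $C$ extends $c$.

In the compact case we must check that $C$ takes values in $\mathcal G$. Let $T$ be the diagonal element of $\mathfrak s$. The elements $\kappa_n(u)$ associated with $\pm T$ involve only the original cocycle, so they are $\mathcal G$-valued. By (H1), so is $C(U_{\pm T})$. These two subgroups generate $L$ by Lemma 3.

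So in both cases $c$ extends to a $\mathcal G$-valued cocycle of $L$. The proof of Theorem B now applies with $H=\widetilde H_0$, and (D1) and (D2) complete the proof. $\blacksquare$
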